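\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{questionintro}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mod}{Mod}
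\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\alb}{alb}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fgl}{\mathfrak{gl}}
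\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\Alt}{{\textstyle\bigwedge}}
\newcommand{\iso}{\simeq}

\title{Arithmetic monodromy of types $E_6$ and $F_4$ from cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the monodromy of the middle cohomology of the Fano surfaces of cubic threefolds, twisted by any nontrivial character of finite order. Its Zariski closure has type $E_6$ when the order is at least three, and type $C_4$ or $F_4$, according to a parity, when the order is two. In every case the monodromy group is arithmetic.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The monodromy group of a family of smooth projective varieties preserves a lattice, and Griffiths and Schmid \cite{GS} asked whether it has finite index in the integral points of its Zariski closure. This can fail \cite{DM}, and the familiar cases where it holds involve classical groups. Kr\"amer, Litt and Maculan \cite{KLM} recently found the first local systems of geometric origin with algebraic monodromy group $E_6$, by twisting the cohomology of Fano surfaces of cubic threefolds with a character of finite order. Their theorem requires the order to exceed a constant which is not explicit, and it describes the monodromy group only through its Zariski closure and its trace field. This leaves the following problem.

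\begin{questionintro}
What is the algebraic monodromy group for a character of arbitrary order, and is the monodromy group arithmetic?
\end{questionintro}

We answer both parts. The group $E_6$ occurs exactly when the order is at least three, a second exceptional group appears in order two, and the monodromy is always arithmetic.

\subsection{Main result}\label{sec:main}

Let $S$ be a smooth connected complex variety and $\cE$ a vector bundle of rank five on $S$. Let $\cY\subset\bbP(\cE)$ be a family of smooth cubic threefolds defined by a section of $\Sym^3\cE^\vee$. We assume that it is \emph{versal}, meaning that $S$ dominates the moduli stack of cubic threefolds. Write $\pi\colon\cF\to S$ for the family of Fano surfaces of lines, fix $s\in S$, and put
\[ F:=\cF_s,\qquad H:=\rH_1(F,\bbZ)\iso\bbZ^{10}. \]
A rank one local system $\bbL$ of finite order on $\cF$ restricts to a character $\chi\colon H\to\bbC^\times$. We study
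\[ \bbV:=\rR^2\pi_*\bbL \quad\text{and its monodromy}\quad \rho_s\colon\pi_1(S,s)\to\GL(\bbV_s). \]
If $\chi\neq1$, then $\bbV$ has rank $27$. Let $M_s^\circ$ be the identity component of the Zariski closure of $\im\rho_s$. The \emph{invariant trace field} $\inv(\rho_s)$ is the intersection of the trace fields of the finite index subgroups of $\im\rho_s$.

Characters of order two come in two kinds. The lattice $H\iso\rH_3(\cY_s,\bbZ)$ carries a unimodular symplectic form $\langle-,-\rangle$. This form has a canonical quadratic refinement $q\colon H/2H\to\bbZ/2\bbZ$, of Arf invariant one, which takes the value $1$ on vanishing cycles \cite{Beauville}. For $0\neq e\in H/2H$, we call
\[ \chi=(-1)^{\langle e,-\rangle}\quad \text{\emph{even} if $q(e)=1$},\quad\text{\emph{odd} if $q(e)=0$}. \]
This is the parity of the Arf invariant of $q+\langle e,-\rangle$. There are $528$ even and $495$ odd characters.

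\begin{maintheorem}
Let $\cY\to S$ be a versal family of smooth cubic threefolds. Let $\bbL$ be a rank one local system of finite order on $\cF$ whose character $\chi$ has order $n\ge2$. Put $K=\bbQ(\zeta_n)$ and $k=K\cap\bbR$, where $\zeta_n=e^{2\pi i/n}$.
\begin{enumerate}
\item We have $\inv(\rho_s)=K$ and
\[
(M_s^\circ,\bbV_s)\iso
\begin{cases}
(E_6,\;V_{27}) & \text{if $n\ge3$},\\
(\Sp_8/\{\pm1\},\;\Alt^2_0\,\bbC^8) & \text{if $n=2$ and $\chi$ is even},\\
(F_4,\;V_{26}\oplus\bbC) & \text{if $n=2$ and $\chi$ is odd}.
\end{cases}
\]
Here $V_d$ is an irreducible representation of dimension $d$, and $\Alt^2_0$ is the primitive part of $\Alt^2$.\smallskip
\item The group $\im\rho_s$ is commensurable with $\bG(\mathcal O_k)$ for a $k$-form $\bG$ of $M_s^\circ$. For $n\ge3$ this is the quasi-split outer form of $E_6$ attached to $K/k$, and for $n=2$ it is the split form over $\bbQ$.\smallskip
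\item Let $\bbL_1,\dots,\bbL_r$ be any rank one local systems of finite order on $\cF$, with characters $\chi_i$, and put $\bbV_i=\rR^2\pi_*\bbL_i$. If $\bbV_1\iso\bbV_2$, then $\chi_1=\chi_2$. If the kernels of the $\chi_i$ are pairwise distinct, then the monodromy group of $\bbV_1\oplus\dots\oplus\bbV_r$ has finite index in the product of those of the $\bbV_i$.
\end{enumerate}
\end{maintheorem}

In particular, the main theorem of \cite{KLM} holds with $n_0=3$, which is optimal. For $n=2$, the authors of \cite[\S1.1]{KLM} expected the group $\Sp_8$. This is correct for even characters and false for odd ones, whose monodromy group is commensurable with $F_4(\bbZ)$. For $n\ge3$ the monodromy group is commensurable with an irreducible lattice in a product of $\varphi(n)/2$ copies of the real group $E_{6(2)}$.

Treating all characters at once, we obtain a positive answer to the question of Griffiths and Schmid for every abelian cover:

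\begin{corollary}\label{cor:covers}
Let $\cY\to S$ be versal, and let $\cF'\to\cF$ be a finite abelian \'etale cover with connected fibers over $S$. Then the monodromy group of $\rH^2(\cF'_s,\bbQ)$ is arithmetic.
\end{corollary}

\subsection{Previous work}

Each of the three groups in the theorem has its own history.

\begin{itemize}
\item[$E_6$:] The closest earlier result is the main theorem of \cite{KLM}. It gives (1), and the first assertion of (3), for orders $n\ge n_0$. Its proof reconstructs $\chi$ from an infinitesimal variation of Hodge structure, and $n_0$ comes from Raynaud's theorem on torsion points. The upper bound $M_s^\circ\subset E_6$ is proved there for all $n\ge2$, from Kr\"amer's computation of the Tannaka group of $F$ \cite{Kramer} and from \cite{LS,JKLM}. We use this upper bound. Motives of type $E_6$ over number fields were constructed earlier in \cite{BCE}.\smallskip

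\item[$F_4$:] Local systems of geometric origin with this group are provided by the rigid local systems of Guralnick, L\"ubeck and Yu \cite{GLY} together with F\ae rgeman's theorem \cite{Faergeman}. In \cite[\S1.2]{KLM} the authors ask for explicit geometric constructions of the exceptional groups other than $E_6$. The odd double covers of Fano surfaces give one for $F_4$.\smallskip

\item[$C_4$:] Donagi \cite{Donagi} showed that the moduli space of cubic threefolds with an even point of order two is birational to that of principally polarized abelian fourfolds. This makes the appearance of $\Sp_8(\bbZ)$ natural, although our proof does not use it.
\end{itemize}

The model for Corollary~\ref{cor:covers} is Looijenga's theorem \cite{Looijenga} on abelian covers of curves, and its genus four case is an input to our proof. To prove arithmeticity we follow Venkataramana's strategy \cite{VenBurau,VenCyclic} of finding a lattice in the unipotent radical of a parabolic subgroup. The nodal degeneration of the Fano surface goes back to Clemens and Griffiths \cite{CG}, and Collino \cite{Collino} used it to compute $\pi_1(F)$.

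\subsection{Ideas of the proof}

When the cubic acquires a node, its Fano surface degenerates to the symmetric square of a curve $C$ of genus four, glued to itself along two copies of $C$. For a suitable vanishing cycle, the logarithm $N$ of the local monodromy is a root element of $E_6$, and its image $W$ is the twisted cohomology of $C$. Moving the nodal cubic produces a subgroup $\Lambda$ of the monodromy group which centralizes $N$. By Looijenga's theorem, $\Lambda$ acts on $W$ through an arithmetic group, of type $A_5$ if $n\ge3$ and of type $C_3$ if $n=2$.

The unipotent radical of the centralizer of $N$ in $E_6$ is a Heisenberg group with abelianization $\Alt^3W$. The main step is to show that the Zariski closure of $\Lambda$ meets this group in more than its center. Otherwise $\bbV_s$ would split into summands of dimensions $12$ and $15$ under a finite index subgroup of $\Lambda$. We exclude this with a second node: the splitting would decompose the image of the second local monodromy logarithm, and that image is indecomposable.

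The module $\Alt^3W$ is irreducible under $\fsl_6$, which forces $E_6$ when $n\ge3$. Under $\fsp_6$ it has two summands, of dimensions $6$ and $14$, and these lead to $C_4$ and $F_4$. We separate the two cases by an invariant algebraic cycle, built from the lines of second type. Finally, the vanishing of $\rH^1$ for lattices of higher rank transfers the main step from the Zariski closure of $\Lambda$ to $\Lambda$ itself, and arithmeticity follows.

\section{The root element technique}\label{sec:lie}

This section contains the group theory. Throughout, $V$ is a complex vector space of dimension $27$, and $\fg\subset\fgl(V)$ is a simple Lie algebra of type $E_6$.

\subsection{The grading attached to a root element}

\begin{lemma}\label{lem:grading}
Let $(N,h,N^-)$ be an $\fsl_2$-triple in $\fg$ such that $N^2=0$ and $W:=\im N$ has dimension $6$. Restriction to $W$ identifies the centralizer of the triple with $\fsl(W)$, and under $\fsl_2\oplus\fsl(W)$ we have
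\begin{equation}\label{eq:branching}
V\iso(\bbC^2\otimes W)\oplus\Alt^2W^\vee,\qquad \fg\iso\fsl_2\oplus\fsl(W)\oplus(\bbC^2\otimes\Alt^3W).
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of $h$ on $V$ are $1,0,-1$, with multiplicities $6,15,6$. The weights of $V$ generate the weight lattice, so $h$ lies in the coroot lattice of any Cartan subalgebra containing it. Moreover $\tr_V(h^2)=12$, which is the value taken on coroots. The coroots are the only vectors of their length in this lattice, so $h$ is a coroot and $N$ is a root vector. Now \eqref{eq:branching} is the branching rule for $A_1\times A_5\subset E_6$, see \cite{MP}.
\end{proof}

Let $\fg_i$ be the eigenspace of $\operatorname{ad}h$ for the eigenvalue $i$. Then $\fg_2=\bbC N$ and $\fg_1\iso\Alt^3W$. The centralizer of $N$ in $\fg$ is
\[ \fsl(W)\ltimes\fu,\qquad \fu:=\fg_1\oplus\fg_2, \]
and $\fu$ is the kernel of its action on $W$.

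\subsection{The recognition result}

The next definition records what a cubic with two nodes will provide.

\begin{definition}\label{def:nodal}
Let $\fp\subset\fg$ be a Lie subalgebra and $N$ a central element of $\fp$. We call $(\fp,N)$ a \emph{nodal pair} if the following hold:
\begin{enumerate}
\item $N^2=0$ and $W:=\im N$ has dimension $6$;
\item the image $\fs$ of $\fp$ in $\fgl(W)$ is $\fsl(W)$, or is $\fsp(W)$ for some symplectic form;
\item there is $N'\in\fp$ with $N'|_W\neq0$ such that $\im N'$ is indecomposable as a module over the centralizer of $N'$ in $\fp$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:recognition}
Let $(\fp,N)$ be a nodal pair contained in a semisimple subalgebra $\fm\subset\fg$. If $\fs=\fsp(W)$, assume that $\fm\neq\fg$. Complete $N$ to an $\fsl_2$-triple in $\fm$ and put $R:=\fm\cap\fg_1$. Then
\[ \fp=\fs\oplus R\oplus\bbC N \]
is the full centralizer of $N$ in $\fm$, and we are in one of the cases of Table~\ref{table:cases}.
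\end{proposition}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llcll}
\toprule
$\fs$ & $R$ & $\dim R$ & Type of $\fm$ & $V$ as an $\fm$-module\\
\midrule
$\fsl(W)$ & $\Alt^3W$ & $20$ & $E_6$ & $V_{27}$\\
$\fsp(W)$ & $W$ & $6$ & $C_4$ & $\Alt^2_0\,\bbC^8$\\
$\fsp(W)$ & $\Alt^3_0W$ & $14$ & $F_4$ & $V_{26}\oplus\bbC$\\
\bottomrule
\end{tabular}
\medskip
\caption{The three cases. In each of them $R$ is an irreducible $\fs$-module.}
\label{table:cases}
\end{table}

\begin{proof}
We first show that $\fp\cap\fu\neq\bbC N$. Suppose that equality holds. Then $\fp$ is a central extension of $\fs$, so $\fp=\fs'\oplus\bbC N$ with $\fs'$ semisimple. By the Levi--Malcev theorem, an element of $\exp(\fu)$ conjugates $\fs'$ into $\fsl(W)$. This element fixes $N$ and acts trivially on $W$. Hence \eqref{eq:branching} gives a decomposition of $\fp$-modules
\[ V=V'\oplus V''\quad\text{with}\quad W\subset V'\quad\text{and}\quad V''\iso\Alt^2W^\vee. \]
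The element $N'|_W\in\fsl(W)$ is nonzero, so $N'$ is nonzero on both summands. Then $\im N'=N'V'\oplus N'V''$ contradicts condition (3).

The subalgebra $\fm$ is graded by $\operatorname{ad}h$. Putting $\fl:=\fm\cap\fsl(W)$, we have
\[ \fm=\fsl_2\oplus\fl\oplus(\bbC^2\otimes R), \]
and the centralizer of $N$ in $\fm$ is $\fl\oplus R\oplus\bbC N$. It follows that $\fs\subset\fl$, and that the $\fl$-module $R$ contains the nonzero $\fs$-module $R':=(\fp\cap\fu)/\bbC N$. The subalgebra generated by $\fg_1$ and $\fg_{-1}$ is an ideal of $\fg$, so $R=\fg_1$ implies $\fm=\fg$.

If $\fs=\fsl(W)$, then $\fg_1$ is irreducible under $\fs$. Thus $R'=R=\fg_1$ and $\fm=\fg$.

If $\fs=\fsp(W)$, then $0\neq R\neq\fg_1$, so $\fl\neq\fsl(W)$. Since $\fsp(W)$ is maximal in $\fsl(W)$, we get $\fl=\fs$. Therefore $R$ is one of the two irreducible summands of $\Alt^3W=W\oplus\Alt^3_0W$, and again $R'=R$. It remains to identify $\fm$ and $V$.

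Let $\pm\epsilon_0$ be the weights of $\bbC^2$ and $\pm\epsilon_1,\pm\epsilon_2,\pm\epsilon_3$ those of $W$. Zero is not a weight of $\bbC^2\otimes R$, so $\fm$ has rank four. If $R=W$, its roots are $\pm2\epsilon_i$ and $\pm\epsilon_i\pm\epsilon_j$ for $i\neq j$ in $\{0,1,2,3\}$, which form a system of type $C_4$. If $R=\Alt^3_0W$, we have in addition the roots $\pm\epsilon_0\pm\epsilon_1\pm\epsilon_2\pm\epsilon_3$, and the type is $F_4$. In both cases \eqref{eq:branching} shows that the nonzero weights of $V$ are the $24$ short roots. So $V$ contains the irreducible module whose highest weight is the highest short root. That module has dimension $27$ for $C_4$ and $26$ for $F_4$.
\end{proof}

\subsection{Consequences for arithmeticity}

We use the following known results.

\begin{theorem}\label{thm:lattices}
Let $\bG$ be a connected absolutely almost simple group over a totally real number field $k$, of $k$-rank at least two. Let $\Gamma\subset\bG(\mathcal O_k)$ be a subgroup.
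\begin{enumerate}
\item Let $\bU^\pm$ be the unipotent radicals of two opposite proper parabolic $k$-subgroups. If $\Gamma$ contains finite index subgroups of both $\bU^\pm(\mathcal O_k)$, then $\Gamma$ has finite index in $\bG(\mathcal O_k)$.
\item Suppose that $\Gamma$ has finite index. Then $\Gamma$ is Zariski dense in $\Res_{k/\bbQ}\bG$, its noncentral normal subgroups have finite index, and $\rH^1(\Gamma,R)=0$ for every finite-dimensional complex representation $R$.
\end{enumerate}
\end{theorem}

Part (1) is due to Tits, Vaserstein, Raghunathan and Venkataramana; this formulation is in \cite[\S2]{VenCyclic}, see also \cite[\S2.6]{VenBurau}. Part (2) combines Borel's density theorem with the normal subgroup theorem and the vanishing theorem of Margulis \cite[ch.~IV and IX]{Margulis}; the latter is restated in \cite[th.~1]{Starkov}.

Let now $\fm$ and $N$ be as in Proposition~\ref{prop:recognition}. Let $k\subset\bbR$ be a totally real number field, and let $\bG$ be a connected $k$-group with $(\Lie\bG)\otimes_k\bbC=\fm$ and $N\in\Lie\bG$. Write $\bQ$ for the identity component of the centralizer of $N$ in $\bG$, write $\bU$ for its unipotent radical, and put $\bS:=\bQ/\bU$.

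\begin{proposition}\label{prop:arithmetic}
Suppose that $\bS$ is quasi-split. Let $\Gamma\subset\bG(\mathcal O_k)$ be Zariski dense in $\bG$. Suppose that $\Gamma\cap\bQ(k)$ has a subgroup $\Lambda$ which is Zariski dense in $\bQ$ and whose image $\overline\Lambda$ in $\bS(k)$ is a finite index subgroup of $\bS(\mathcal O_k)$. Then $\bG$ is quasi-split, and $\Gamma$ has finite index in $\bG(\mathcal O_k)$.
\end{proposition}

\begin{proof}
The stabilizer $\bP\subset\bG$ of the line $kN$ has complex Lie algebra $\fm\cap\fg_{\ge0}$. It is therefore a parabolic $k$-subgroup with unipotent radical $\bU$, and $\bS$ is the derived group of $\bP/\bU$. Hence $\bG$ is quasi-split. As $\bS$ is quasi-split of type $A_5$ or $C_3$, both $\bS$ and $\bG$ have $k$-rank at least three.

The bracket $R\times R\to\bbC N$ is nondegenerate. Indeed, $\operatorname{ad}N^-$ maps $R$ isomorphically onto $\fm\cap\fg_{-1}$, which is dual to $R$ under the Killing form. So $\bZ:=[\bU,\bU]$ has Lie algebra $kN$, and $R_k:=(\bU/\bZ)(k)$ is a $k$-form of the representation $R$ of $\bS$. Let $A\subset R_k$ be the image of $\Lambda\cap\bU(k)$.

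We claim that $A\neq0$. Otherwise the image of $\Lambda$ in
\[ (\bQ/\bZ)(\bbC)\iso\bS(\bbC)\ltimes R \]
is the graph of a cocycle $\overline\Lambda\to R$. By Theorem~\ref{thm:lattices}(2) this cocycle is a coboundary. The image of $\Lambda$ then lies in a conjugate of $\bS(\bbC)$, which contradicts its Zariski density.

Next, $R_k\otimes_\bbQ\bbC$ is the sum of the modules $R_k\otimes_{k,\sigma}\bbC$ over the embeddings $\sigma$ of $k$. They are irreducible and pairwise nonisomorphic under $\overline\Lambda$, because $\overline\Lambda$ is Zariski dense in $\Res_{k/\bbQ}\bS$. The submodule $A\otimes_\bbZ\bbC$ projects nontrivially to each of them, so $A$ spans $R_k$ over $\bbQ$. It follows that $\Lambda\cap\bU(k)$ is Zariski dense in the unipotent group $\Res_{k/\bbQ}\bU$, and hence has finite index in $\bU(\mathcal O_k)$.

The Weyl element of the $\fsl_2$-triple conjugates $\bP_\bbC$ to an opposite parabolic subgroup. So the elements $g$ for which $g\bP g^{-1}$ is opposite to $\bP$ form a nonempty Zariski open set, and this set contains some $\gamma\in\Gamma$. We conclude by applying Theorem~\ref{thm:lattices}(1) to $\bU$ and $\gamma\bU\gamma^{-1}$.
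\end{proof}

\section{The surface of lines on a nodal cubic threefold}\label{sec:fano}

\subsection{Main results}\label{sec:fano-results}

Let $\cU$ be the space of smooth cubic forms in five variables. Fix a base point, with cubic $Y$ and Fano surface $F$, and put $\Pi:=\pi_1(\cU)$. The group $H=\rH_1(F,\bbZ)$ is torsion free \cite{Collino}, and the universal line identifies it $\Pi$-equivariantly with $\rH_3(Y,\bbZ)$. Moreover,
\[ \rH^2(F,\bbQ)=\Alt^2\,\rH^1(F,\bbQ),\qquad c_1(F)^2=45,\qquad c_2(F)=27, \]
see \cite{CG} or \cite[ch.~5]{Huybrechts}.

Let $\chi$ be a character of $H$ of order $n$, and define $K$ and $k$ as in the main theorem. We regard $\chi$ as a local system with structure group $\mu_n$ and put $V_\chi:=\rH^2(F,\chi)$. This space has a natural $K$-structure $V_{\chi,K}$. If $\chi\neq1$, the other cohomology groups vanish and $\dim V_\chi=27$, by \cite[proof of lemma~3.3]{KLM}.

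An element of $\Pi$ which fixes $\chi$ acts on $V_{\chi,K}$ once it is lifted to the cyclic cover of $F$ defined by $\chi$. Changing the lift multiplies the action by an element of $\mu_n$. For a homomorphism $\Pi'\to\Pi$, let
\[ \Gamma_\chi(\Pi')\subset\GL(V_{\chi,K}) \]
be the group of all maps obtained in this way from the stabilizer of $\chi$ in $\Pi'$. This stabilizer has finite index. Put $\Gamma_\chi:=\Gamma_\chi(\Pi)$, and let $M_\chi^\circ\subset\GL(V_\chi)$ be the identity component of its Zariski closure.

A \emph{meridian} is an element $t\in\Pi$ conjugate to a small loop around the smooth locus of the discriminant. It acts on $H$ by $x\mapsto x\pm\langle x,\delta\rangle\delta$, where $\pm\delta$ is its \emph{vanishing cycle}. Let $\Delta\subset H$ be the set of vanishing cycles. We put $\Delta_\chi:=\Delta$ if $\chi=1$, and otherwise
\[ \Delta_\chi:=\{\delta\in\Delta:\ \chi(\delta)=1\ \text{and}\ \chi|_{\delta^\perp}\neq1\}. \]

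\begin{theorem}\label{thm:local}
Let $t$ be a meridian with vanishing cycle $\delta$. If $\delta\in\Delta_\chi$, then $t$ has a lift which acts on $V_\chi$ as a nontrivial unipotent map. Otherwise $\Gamma_\chi(\langle t\rangle)$ is finite. The set $\Delta_\chi$ generates $\ker\chi$.
\end{theorem}

The second result supplies the hypotheses of Section~\ref{sec:lie}. For $n=2$, a skew-hermitian form is understood to be a symplectic form, and $\SU$ stands for $\Sp$.

\begin{theorem}\label{thm:boundary}
Suppose that $n\ge2$. There are subgroups $\Lambda'\subset\Lambda\subset\Gamma_\chi$ and unipotent elements $\exp N,\ \exp N'\in\Lambda'$, with $N,N'$ nilpotent, such that:
\begin{enumerate}
\item $\Lambda$ centralizes $N$, we have $N^2=0$, and $W_K:=N(V_{\chi,K})$ has dimension $6$;
\item the image of $\Lambda$ in $\GL(W_K)$ is commensurable with $\SU(W_K)(\mathcal O_k)$, for a hyperbolic skew-hermitian form on $W_K$;
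\item $\Lambda'$ centralizes $N'$, the map $N'$ is nonzero on $W_K$, and $N'(V_\chi)$ is indecomposable under every finite index subgroup of $\Lambda'$.
\end{enumerate}
\end{theorem}

The third result separates the two parities.

\begin{theorem}\label{thm:parity}
Suppose that $n=2$. If $\chi$ is even, then $M_\chi^\circ$ acts irreducibly on $V_\chi$. If $\chi$ is odd, then it fixes a nonzero vector.
\end{theorem}

\subsection{Vanishing cycles}

By Beauville's theorem \cite[th.~4]{Beauville}, the image of $\Pi$ in $\Sp(H)$ is the stabilizer of $q$. Vanishing cycles are primitive and satisfy $q(\delta)=1$. Call $(\delta_1,\delta_2)$ an \emph{admissible pair} if it is a basis of a primitive isotropic sublattice of $H$ and $q(\delta_1)=q(\delta_2)=1$.

\begin{lemma}\label{lem:lattice}
Let $\chi$ be a character of order $n\ge1$.
\begin{enumerate}
\item The group $\Pi$ is transitive on primitive vectors with $q=1$, and on admissible pairs. In particular, $\Delta$ is the set of all primitive vectors with $q=1$.
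\item There is an admissible pair with $\chi(\delta_1)=\chi(\delta_2)=1$ and $\chi(\delta_1^\perp\cap\delta_2^\perp)=\mu_n$.
\item The set $\Delta_\chi$ generates $\ker\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\langle x,y\rangle=1$, then $q(x)+q(y)+q(x+y)=1$. So every unimodular sublattice of $H$ has a symplectic basis $(x_i,y_i)$ with $q(x_i)=1$ for all $i$.

(1) Given one such vector or an admissible pair $(\delta_i)$, choose mutually orthogonal vectors $\delta_i^*$ dual to the $\delta_i$. Choose $w$ orthogonal to all these vectors with $q(w)=1$. Adding $w$ to $\delta_i^*$ where necessary, we arrange that $q(\delta_i^*)=0$. The orthogonal complement of the $\delta_i,\delta_i^*$ then has the same Arf invariant as $H$. The claim follows, since unimodular symplectic lattices with a quadratic refinement are classified by rank and Arf invariant.

(2) Write $\chi=\zeta_n^{\langle e,-\rangle}$ with $e\in H$ primitive, and choose $e^*$ with $\langle e,e^*\rangle=1$. Let $H'$ be the orthogonal complement of $e,e^*$, with a basis $x_1,y_1,\dots,x_4,y_4$ as above. The pair $(x_1,x_2)$ has the required properties.

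(3) Suppose that $\delta\in\ker\chi$ has $q(\delta)=1$ and that its component in $H'$ is primitive. Then $\delta^\perp$ meets $e^*+H'$, so $\delta\in\Delta_\chi$. In particular $x_j\in\Delta_\chi$ for all $j$. Let $z$ be a member of the basis $e,ne^*,x_1,\dots,y_4$ of $\ker\chi$, and choose two indices $j\neq l$ which do not occur in $z$. One of $z+x_j$ and $z+x_j+x_l$ has $q=1$ and hence lies in $\Delta_\chi$. Thus $z$ is in the span of $\Delta_\chi$.
\end{proof}

\subsection{One node: proof of Theorem~\ref{thm:local}}\label{sec:one-node}

A cubic $Y_0$ with a node at $p=[1:0:0:0:0]$ has an equation $x_0f_2+f_3$, where $f_d$ is a form of degree $d$ in $x_1,\dots,x_4$ and $f_2$ is nondegenerate. The lines through $p$ are parametrized by
\[ C=\{f_2=f_3=0\}\subset\bbP^3. \]
Suppose that $p$ is the only singular point. Then $C$ is a smooth canonical curve of genus four. The Fano surface $F_0$ of $Y_0$ has singular locus $C$ and normalization $\nu\colon\Sym^2C\to F_0$. The map $\nu$ identifies the images of the two embeddings
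\[ \iota_\pm\colon C\to\Sym^2C,\qquad x\mapsto g_\pm-x, \]
where $g_\pm$ are the two trigonal pencils. These images are disjoint. See \cite{CG} and \cite[\S2]{GK} for these facts.

We recall why the degeneration is semistable. After a linear change of coordinates depending holomorphically on the form, the nearby cubic forms are $\tau x_0^3+x_0f_2+f_3$, with $\tau$, $f_2$, $f_3$ varying. Here $\tau$ is a local equation of the discriminant. Up to renumbering, a line close to a line through $p$ is spanned by $(1,y)$ and $(0,z)$ with $y$ small, $y_1=0$ and $z_1=1$. In terms of the polarizations of $f_2$ and $f_3$, it lies on the cubic if and only if
\[ f_3(z)=0,\quad f_2(z)+3f_3(y,z,z)=0,\quad 2f_2(y,z)+3f_3(y,y,z)=0,\quad \tau=-f_2(y)-f_3(y). \]
For fixed $f_2,f_3$, the first three equations define a threefold which is smooth along $C=\{y=0\}$. The normal space to $C$ at $z$ is $z^\perp/\bbC z$, and $f_2$ is nondegenerate on it. By the Morse lemma with parameters, the family of Fano surfaces has the local form $\tau=uv$ along $C$, uniformly in $f_2,f_3$. Away from $C$ the family is smooth.

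Let $\Pi_1$ be the fundamental group of the circle bundle of normal directions along the locus of one-nodal cubic forms. The class $t$ of the fiber is central in $\Pi_1$. A path to the base point gives a homomorphism $\Pi_1\to\Pi$ which sends $t$ to a meridian, and every meridian arises from some path. Let $\delta$ be its vanishing cycle. The family of curves $C$ gives a homomorphism
\[ \Pi_1\to\Mod(C) \]
to the mapping class group. Its image has finite index, because the one-nodal locus dominates $\cM_4$.

By the local form $\tau=uv$, the specialization map $F\to F_0$ collapses an oriented circle bundle $E\to C$ and is a homeomorphism elsewhere. The geometric monodromy of $t$ is a Dehn twist along the fibers of $E$, supported in a collar of $E$.

\begin{lemma}\label{lem:homology}
The fiber of $E\to C$ has class $\pm\delta$. Specialization identifies $\rH_1(F_0,\bbZ)$ with $H/\bbZ\delta$, and the inclusion $C\subset F_0$ induces a $\Pi_1$-equivariant isomorphism $\rH_1(C,\bbZ)\iso\delta^\perp/\bbZ\delta$.
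\end{lemma}

\begin{proof}
Up to homotopy, $F_0$ is obtained from $F$ by attaching the disc bundle of $E$. Hence $\rH_1(F_0,\bbZ)=H/\bbZ c$, where $c$ is the class of the fiber. Both maps $\iota_\pm$ induce $-1$ on $\rH_1(C,\bbZ)=\rH_1(\Sym^2C,\bbZ)$, so we have an exact sequence
\[ 0\to\rH_1(C,\bbZ)\to\rH_1(F_0,\bbZ)\to\bbZ\to0. \]
Thus $H/\bbZ c$ is free of rank nine, and $c$ is primitive. The resulting surjection $\lambda\colon H\to\bbZ$ is the intersection number with $E$, so the Dehn twist acts by $x\mapsto x\pm\lambda(x)c$. Comparing with $x\mapsto x\pm\langle x,\delta\rangle\delta$ gives $c=\pm\delta$ and $\ker\lambda=\delta^\perp$.
\end{proof}

If $\chi(\delta)=1$, then $\chi$ descends to $F_0$, and we write $\psi$ for its restriction to $C$.

\begin{proposition}\label{prop:one-node}
Let $\chi$ have order $n\ge2$.
\begin{enumerate}
\item If $\chi(\delta)\neq1$, then $\Gamma_\chi(\langle t\rangle)$ is finite.
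\item If $\chi(\delta)=1$ and $\psi\neq1$, then $t$ has a unique lift acting unipotently on $V_\chi$. Its logarithm $N$ commutes with $\Gamma_\chi(\Pi_1)$ and satisfies $N^2=0$. There is an isomorphism $\im N\iso\rH^1(C,\psi)$ which is defined over $K$ and is equivariant, up to scalars in $\pm\mu_n$, for the stabilizer of $\chi$ in $\Pi_1$.
\item If $\chi(\delta)=1$ and $\psi=1$, then $\Gamma_\chi(\langle t\rangle)$ is finite, and every finite index subgroup of $\Gamma_\chi(\Pi_1)$ acts irreducibly on $V_\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) As $\chi$ is nontrivial on the fibers of $E$, we have $\rH^*(E,\chi)=0$. Hence $V_\chi$ is the compactly supported cohomology of the complement of a closed collar of $E$. This complement is connected, and the Dehn twist is the identity on it. So $t^n$, which fixes $\chi$, acts by a scalar in $\mu_n$.

Suppose now that $\chi(\delta)=1$. Then $\chi$ extends to the total space of the family over a small neighborhood of the nodal form, and its nearby cycles are $\Psi(\bbC)\otimes\chi$. For the local model $\tau=uv$, the monodromy on the perverse sheaf $\Psi(\bbC)[2]$ is unipotent, and its logarithm $N$ has square zero. Its monodromy filtration has graded pieces $\bbC_C[1]$, $\nu_*\bbC[2]$, $\bbC_C[1]$, and $N$ maps the top piece isomorphically to the bottom one; see for instance \cite[\S\S3--4]{Illusie}. After tensoring with $\chi$, we get a spectral sequence converging to $\rH^*(F,\chi)$ with three columns
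\begin{equation}\label{eq:columns}
\rH^{*-1}(C,\psi),\qquad \rH^*(\Sym^2C,\nu^*\chi),\qquad \rH^{*-1}(C,\psi).
\end{equation}
Here $\nu^*\chi$ pulls back to $\psi^{-1}\boxtimes\psi^{-1}$ on $C\times C$.

The construction is defined over $K$. It is locally constant on the circle bundle of normal directions, because the local form $\tau=uv$ holds with parameters. The only choices are the extension of $\chi$, which is unique up to automorphisms in $\mu_n$, and the order of the two branches along $C$, which changes the identification of the outer columns by a sign. So the stabilizer of $\chi$ in $\Pi_1$ acts on the spectral sequence up to $\mu_n$. On the terms \eqref{eq:columns} it acts through $\Mod(C)$, up to $\pm\mu_n$. The unipotent lift $\exp N$ of $t$ is unique, as the other lifts are scalar multiples of it. Since $t$ is central, it follows that $N$ commutes with $\Gamma_\chi(\Pi_1)$.

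(2) If $\psi\neq1$, then $\rH^*(C,\psi^{\pm1})$ is concentrated in degree one. All three columns are then concentrated in degree $*=2$. So $V_\chi$ has a filtration with graded pieces
\[ \rH^1(C,\psi),\qquad\Alt^2\,\rH^1(C,\psi^{-1}),\qquad\rH^1(C,\psi), \]
and $\im N$ is the bottom piece.

(3) If $\psi=1$, the middle column contains $\Alt^2_0\,\rH^1(C,\bbC)$ in degree two. This space has dimension $27$ and is irreducible under every finite index subgroup of $\Mod(C)$. The terms of the outer columns have dimension at most $8$, so it survives as a subquotient of $V_\chi$. It is all of $V_\chi$ by dimension. Finally $N=0$ by Schur's lemma.
\end{proof}

Theorem~\ref{thm:local} now follows from Lemma~\ref{lem:lattice}(3), Lemma~\ref{lem:homology} and Proposition~\ref{prop:one-node} when $\chi\neq1$. For $\chi=1$, it remains only to note that a transvection of $H$ acts on $\Alt^2H^\vee$ as a nontrivial unipotent map.\qed

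\subsection{Prym representations in genus four}

Let $C$ be a closed oriented surface of genus four, and let $\psi$ be a character of $\rH_1(C,\bbZ)$ of order $n\ge2$. The $K$-structure $W_K$ of $\rH^1(C,\psi)$ has dimension six and carries a nondegenerate skew-hermitian intersection form. We need the following special case of Looijenga's theorem.

\begin{theorem}[{\cite{Looijenga}}]\label{thm:looijenga}
The lifts of the mapping classes which fix $\psi$ act on $W_K$ through a group commensurable with $\SU(W_K)(\mathcal O_k)$.
\end{theorem}

\begin{lemma}\label{lem:curve}
Let $a\subset C$ be a nonseparating simple closed curve with $\psi(a)=1$ and $\psi(a^\perp)=\mu_n$. Then the form on $W_K$ is hyperbolic, and the Dehn twist about $a$ acts, up to $\mu_n$, as a nontrivial transvection. Moreover, $\rH^1(C,\psi)$ is indecomposable under every finite index subgroup of the stabilizer of $(a,\psi)$ in $\Mod(C)$.
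\end{lemma}

\begin{proof}
Choose a class $b$ with $a\cdot b=1$. After adding an element of $a^\perp$, we have $\psi(b)=1$. We can then extend $a,b$ to a symplectic basis such that $\psi$ is trivial on all its members but the last. Realize this basis by a standard system of curves starting with $a$, see \cite[ch.~6]{FM}. This gives a subsurface $\Sigma\supset a$ of genus three, with one boundary component, on which $\psi$ is trivial. The composite
\[ \rH^1(\Sigma,\partial\Sigma;K)\to W_K\to\rH^1(\Sigma,K) \]
is an isomorphism, and all three spaces have dimension six. So $W_K\iso\rH_1(\Sigma,K)$, compatibly with the intersection forms and with the mapping classes supported in $\Sigma$. This proves the first two claims.

The mapping classes supported in $\Sigma$ which fix $a$ realize the whole stabilizer of its class in $\Sp_6(\bbZ)$. A finite index subgroup of this stabilizer contains a nonzero power of the transvection along each $v\in\rH_1(\Sigma,\bbZ)$ orthogonal to $a$. So an invariant subspace is stable under $x\mapsto(x\cdot v)v$ for all such $v$. By polarization it is also stable under
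\[ x\mapsto(x\cdot v)a+(x\cdot a)v. \]
Let $x\notin\bbC a$ be in the subspace. If $x\cdot a\neq0$, apply the first map with $v=a$. If $x\cdot a=0$, apply the second with $x\cdot v\neq0$. In both cases we get a nonzero multiple of $a$. Hence every nonzero invariant subspace contains $a$.
\end{proof}

\subsection{Two nodes: proof of Theorem~\ref{thm:boundary}}

Let $\cP\supset\cU$ be the open set of cubic forms with at most two nodes and no other singularities. Evaluations at two distinct points are independent linear functionals on cubic forms. So $D:=\cP\smallsetminus\cU$ is a normal crossing divisor, with one local branch for each node. Let $D_1$ be the variety of pairs $(f,p)$ with $f\in\cP$ and $p$ a node of $f$. Let $D_2$ be the variety of triples $(f,p_1,p_2)$ with two distinct nodes. Both are smooth and irreducible, being open in vector bundles over homogeneous spaces.

The curve $C$ of lines through $p$ is defined on all of $D_1$. The blowup of the cubic at $p$ is the blowup of $\bbP^3$ along $C$. Where $C$ is given by $g(x,y)=0$ on the quadric, the singular points of this blowup have the form $uv=g(x,y)$. Hence a second node of the cubic corresponds to a node of $C$, and conversely. A curve of bidegree $(3,3)$ with a single node is irreducible. We therefore get a morphism $D_1\to\overline{\cM}_4$.

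The image of this morphism is open. Indeed, a small deformation of a stable curve which is canonically embedded as a complete intersection on a smooth quadric is again of this form. It follows that each of the two projections $D_2\to D_1$ induces a dominant map from $D_2$ to the divisor of irreducible nodal curves.

Let $\widehat\cP$ be the real oriented blowup of $\cP$ along the branches of $D$. It is a manifold with corners with interior $\cU$, so its fundamental group is $\Pi$. Its face $\widehat D_1$ over $D_1$ is a manifold with boundary, whose interior is the circle bundle of Section~\ref{sec:one-node}. Its corner $\widehat D_2$ is a principal $S^1\times S^1$-bundle over $D_2$. The two projections lift to maps $j_1,j_2\colon\widehat D_2\to\widehat D_1$, which have the same composite to $\widehat\cP$.

Choose $b\in\widehat D_2$ and a path from its image to the base point of $\cU$. Put
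\[ \Pi_{12}:=\pi_1(\widehat D_2,b),\qquad\Pi_i:=\pi_1(\widehat D_1,j_i(b))\quad(i=1,2). \]
We get homomorphisms $\Pi_{12}\to\Pi_i\to\Pi$ whose composite does not depend on $i$. The two circles give central elements $t_1,t_2\in\Pi_{12}$. Each pair $(\Pi_i,t_i)$ is a copy of the pair $(\Pi_1,t)$ of Section~\ref{sec:one-node}; let $\delta_i$ be its vanishing cycle and $C_i$ its curve of genus four.

\begin{lemma}\label{lem:two-nodes}
Let $\{i,j\}=\{1,2\}$. The element $t_j$ maps to the Dehn twist about a nonseparating curve $a_i\subset C_i$, and $\Pi_{12}$ maps onto a finite index subgroup of the stabilizer of $a_i$ in $\Mod(C_i)$. The pair $(\delta_1,\delta_2)$ is admissible. The projection $\delta_i^\perp\to\rH_1(C_i,\bbZ)$ sends $\delta_j$ to $\pm a_i$ and sends $\delta_1^\perp\cap\delta_2^\perp$ onto $a_i^\perp$.
\end{lemma}

\begin{proof}
Let $a_i$ be the curve which is pinched when the node $p_j$ appears. It is nonseparating, as the limit curve is irreducible. Write the two-nodal cubic as $x_0f_2+f_3$ with respect to $p_i$. Perturb $f_3$ by a form which does not vanish at the node of the curve. This perturbation is transverse to the $j$-th branch of $D$ and smooths the node of the curve to first order. So $t_j$ maps to the Dehn twist about $a_i$.

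The image of $\Pi_{12}$ stabilizes $a_i$. The quotient of the stabilizer by the Dehn twist is the orbifold fundamental group of the moduli space of irreducible one-nodal curves of genus four. The map from $\Pi_{12}$ to this quotient is induced by the dominant map from $D_2$, so its image has finite index.

Since $t_1$ and $t_2$ commute, we have $\langle\delta_1,\delta_2\rangle=0$. On $\delta_i^\perp/\bbZ\delta_i\iso\rH_1(C_i,\bbZ)$, the map $t_j-1$ is given both by $x\mapsto\pm\langle x,\delta_j\rangle\delta_j$ and by $x\mapsto\pm(x\cdot a_i)a_i$. Comparing images and kernels gives the last assertion. In particular $\delta_j$ is primitive modulo $\delta_i$, so the pair is admissible.
\end{proof}

Changing the path moves $(\delta_1,\delta_2)$ by an arbitrary element of $\Pi$. By Lemma~\ref{lem:lattice}, we may therefore assume that
\[ \chi(\delta_1)=\chi(\delta_2)=1\quad\text{and}\quad\chi(\delta_1^\perp\cap\delta_2^\perp)=\mu_n. \]
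The induced characters $\psi_i$ on $C_i$ then satisfy $\psi_i(a_i)=1$ and $\psi_i(a_i^\perp)=\mu_n$. So Proposition~\ref{prop:one-node}(2) and Lemma~\ref{lem:curve} apply at both nodes. Let $\exp N$ and $\exp N'$ be the unipotent lifts of $t_1$ and $t_2$, and put
\[ \Lambda:=\Gamma_\chi(\Pi_1),\qquad\Lambda':=\Gamma_\chi(\Pi_{12})\subset\Gamma_\chi(\Pi_1)\cap\Gamma_\chi(\Pi_2). \]
At the first node we have $\im N\iso\rH^1(C_1,\psi_1)$. This gives (1), and (2) follows from Theorem~\ref{thm:looijenga} and Lemma~\ref{lem:curve}. On this space $t_2$ acts, up to a scalar, as the Dehn twist about $a_1$, so $N'$ is nonzero on it. At the second node we have $\im N'\iso\rH^1(C_2,\psi_2)$. Up to scalars, $\Lambda'$ acts on this space through a finite index subgroup of the stabilizer of $(a_2,\psi_2)$. Hence (3) follows from Lemma~\ref{lem:curve}.\qed

\subsection{Lines of second type: proof of Theorem~\ref{thm:parity}}

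Suppose that $\chi$ is even. By Lemma~\ref{lem:lattice}(1), we have $\chi=(-1)^{\langle\delta,-\rangle}$ for a vanishing cycle $\delta$. This character is trivial on $\delta^\perp$, so Proposition~\ref{prop:one-node}(3) shows that $M_\chi^\circ$ acts irreducibly.

By the theorems of Beauville and Witt, $\Pi$ permutes the odd characters transitively. It therefore suffices to find one character of order two for which $M_\chi^\circ$ fixes a nonzero vector: by the previous paragraph, such a character is odd.

We may replace $\cU$ by a dense Zariski open subset, as its fundamental group surjects onto $\Pi$. For general $Y$, the lines of second type form a smooth curve $B\subset F$, which is bicanonical and hence connected. For $\ell\in B$ there is a unique plane which cuts out a cycle $2\ell+r(\ell)$ on $Y$; see \cite[ch.~2, \S2 and ch.~5, \S1]{Huybrechts}. This defines a morphism $r\colon B\to F$.

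The Albanese map $\alb$ of $F$ is the Abel--Jacobi map, and all plane sections of $Y$ are rationally equivalent. So $\alb(r(\ell))+2\alb(\ell)$ is constant on $B$. This has two consequences. First, $r_*\rH_1(B,\bbZ)\subset2H$. Second, since $\alb$ induces an isomorphism on $\rH_2(-,\bbQ)$,
\[ r_*[B]=4[B]=8\,c_1(\omega_F). \]
The class of the curve $r(B)$ was first computed by Lahoz, Naranjo and Rojas \cite{LNR}.

Let $\varpi\colon F'\to F$ be the Galois cover with group $H/2H$. By the first consequence, $r$ lifts to a map $r'\colon B\to F'$, unique up to deck transformations. Decompose the integral class $\beta:=r'_*[B]$ as
\[ \beta=\sum_{\chi^2=1}\beta_\chi\ \in\ \rH^2(F',\bbQ)=\bigoplus_{\chi^2=1}V_{\chi,\bbQ}. \]
The construction works in families, so any lift of a monodromy transformation sends $\beta$ to one of its translates under $H/2H$. Hence $\Gamma_\chi$ preserves $\beta_\chi$ up to sign, and $M_\chi^\circ$ fixes $\beta_\chi$.

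Suppose that $\beta_\chi=0$ for all $\chi\neq1$. Then $\beta=2^{-10}\varpi^*\varpi_*\beta$, so
\[ \beta^2=\frac{(8\,c_1(\omega_F))^2}{2^{10}}=\frac{45}{16}. \]
This is impossible for an integral class. So $\beta_\chi\neq0$ for some $\chi$ of order two.\qed

\section{Proof of the main theorem}

\subsection{Statements}

We keep the notation of Section~\ref{sec:fano-results}. The group $\Gamma_\chi$ preserves the lattice in $V_{\chi,K}$ given by cohomology with coefficients in $\mathcal O_K$. It also preserves the nondegenerate hermitian form given by Poincar\'e duality, which is a symmetric bilinear form if $n\le2$. The isometry group of this form is an algebraic group over $k$. Its base change to $\bbC$ is $\GL(V_\chi)$ if $n\ge3$, and the orthogonal group of $V_\chi$ if $n\le2$.

Let $\bG_\chi$ be the identity component of the Zariski closure of $\Gamma_\chi$ in this $k$-group. The Zariski closure of a set of rational points commutes with field extension, so $\bG_\chi$ is a $k$-form of $M_\chi^\circ$.

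\begin{theorem}\label{thm:precise}
Let $\chi$ have order $n\ge2$. Then $(M_\chi^\circ,V_\chi)$ is as in part \textup{(1)} of the main theorem, $\bG_\chi$ is the form described in part \textup{(2)}, and $\Gamma_\chi$ is commensurable with $\bG_\chi(\mathcal O_k)$.
\end{theorem}

The commensurability also holds for $\chi=1$, with $\bG_\chi=\Sp_{10}/\{\pm1\}$, by Beauville's theorem.

\begin{theorem}\label{thm:distinct}
Let $\chi_1,\chi_2$ be characters of finite order. If $V_{\chi_1}$ and $V_{\chi_2}$ are isomorphic as projective representations of some finite index subgroup of $\Pi$, then $\chi_1=\chi_2$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:precise}}

The character $\chi$ extends to a local system of finite order on some versal family, for instance over a finite \'etale cover of the space of cubic forms with a marked line. Hence $\fm:=\Lie M_\chi^\circ$ is semisimple, by \cite[cor.~4.2.9]{Deligne}. By \cite[lemma~4.3]{KLM}, which applies to every nontrivial $\chi$ of finite order, $\fm$ is contained in a simple subalgebra $\fg\subset\fgl(V_\chi)$ of type $E_6$.

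Take $\Lambda,\Lambda',N,N'$ from Theorem~\ref{thm:boundary}, and let $\fp\subset\fm$ be the Lie algebra of the Zariski closure of $\Lambda$. We check that $(\fp,N)$ is a nodal pair. The logarithms $N$ and $N'$ lie in $\fp$, and Theorem~\ref{thm:boundary}(1) gives the first condition of Definition~\ref{def:nodal}. By Theorem~\ref{thm:boundary}(2) and Borel density,
\[ \fs=\fsl(W)\ \text{ if } n\ge3,\qquad\fs=\fsp(W)\ \text{ if } n=2. \]
The Lie algebra of the Zariski closure of $\Lambda'$ lies in the centralizer of $N'$ in $\fp$. A decomposition of $\im N'$ under this centralizer would thus be preserved by a finite index subgroup of $\Lambda'$. So Theorem~\ref{thm:boundary}(3) gives the last condition.

If $n=2$, then $V_\chi$ is self-dual under $\fm$, and therefore $\fm\neq\fg$. Proposition~\ref{prop:recognition} now shows that $\fm=\fg$ for $n\ge3$, and that $\fm$ has type $C_4$ or $F_4$ for $n=2$. By Theorem~\ref{thm:parity} and the last column of Table~\ref{table:cases}, the type is $C_4$ for even $\chi$ and $F_4$ for odd $\chi$. This determines $(M_\chi^\circ,V_\chi)$.

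We turn to arithmeticity. The element $N$ lies in $\Lie\bG_\chi$, so we may define $\bQ$, $\bU$, $\bS$ as before Proposition~\ref{prop:arithmetic}. By Proposition~\ref{prop:recognition}, the complex Lie algebra of $\bQ$ is $\fp$. After passing to a finite index subgroup, $\Lambda$ is therefore a Zariski dense subgroup of $\bQ(k)$, and it acts on $W_K$ through a finite index subgroup of $\SU(W_K)(\mathcal O_k)$. It follows that the homomorphism
\[ \bQ\to\Res_{K/k}\GL(W_K) \]
has image $\SU(W_K)$. It induces an isogeny $\bS\to\SU(W_K)$, which is an isomorphism because the target is simply connected. The form on $W_K$ is hyperbolic, so $\bS$ is quasi-split. Proposition~\ref{prop:arithmetic}, applied to $\Gamma_\chi\cap\bG_\chi(k)$, shows that $\bG_\chi$ is quasi-split and that $\Gamma_\chi$ is commensurable with $\bG_\chi(\mathcal O_k)$.

Quasi-split groups of types $C_4$ and $F_4$ are split. For $n\ge3$, the Galois action on the Dynkin diagram $E_6$ is determined by its restriction to the subdiagram $A_5$ belonging to $\bS$. There it is the nontrivial action of $\Gal(K/k)$. This identifies $\bG_\chi$.\qed

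\subsection{Proof of Theorem~\ref{thm:distinct}}

By Theorem~\ref{thm:local}, a vanishing cycle lies in $\Delta_\chi$ if and only if a suitable power of its meridian has infinite order in the projective representation $V_\chi$. So $\Delta_{\chi_1}=\Delta_{\chi_2}$, and hence $\ker\chi_1=\ker\chi_2$. Writing $\chi:=\chi_1$, we get $\chi_2=\sigma\circ\chi$ for some $\sigma\in\Gal(K/\bbQ)$. Thus $V_{\chi_2}$ is the Galois conjugate $V_\chi^\sigma$. We may assume that $n\ge3$.

On a finite index subgroup of $\bG_\chi(\mathcal O_k)$, the representations $V_\chi$ and $V_\chi^\sigma$ differ by a character. This character has finite order, since both have trivial determinant. So they are isomorphic on a smaller finite index subgroup. By Borel density they are then isomorphic as representations of $(\Res_{k/\bbQ}\bG_\chi)_\bbC$.

This group is a product of copies of $E_6$ indexed by the embeddings of $k$. The two representations factor through the copies indexed by the identity and by $\sigma|_k$, so $\sigma|_k$ is the identity. If $\sigma$ were complex conjugation, the hermitian form would give $V_\chi\iso V_\chi^\sigma\iso V_\chi^\vee$, which is false for $E_6$. Hence $\sigma=1$.\qed

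\subsection{Proof of the main theorem}

Let $\widetilde S\to S$ be the frame bundle of $\cE$. The map $\pi_1(\widetilde S)\to\pi_1(S)$ is surjective, so we may replace $S$ by $\widetilde S$. The family is then pulled back along a morphism $S\to\cU$, which is dominant by versality. Therefore the image of $\pi_1(S)\to\Pi$ has finite index.

If $\bbL$ has order $m$ on $\cF$, then $\rho_s(\gamma)$ agrees, up to a scalar in $\mu_m$, with the action on $V_\chi$ of the image of $\gamma$ in $\Pi$. Thus $\im\rho_s$ is commensurable with $\Gamma_\chi$. Theorem~\ref{thm:precise} gives (2) and the description of $(M_s^\circ,\bbV_s)$ in (1). Theorem~\ref{thm:distinct} gives the first assertion of (3).

For the trace field we argue as in \cite[\S4.4]{KLM}. Every finite index subgroup of $\im\rho_s$ contains a finite index subgroup $\Gamma'$ of $\Gamma_\chi$, and the traces of $\Gamma'$ lie in $K$. If $\sigma\in\Gal(K/\bbQ)$ fixes these traces, then the semisimple representations $V_\chi$ and $V_\chi^\sigma=V_{\sigma\circ\chi}$ of $\Gamma'$ are isomorphic. Theorem~\ref{thm:distinct} gives $\sigma=1$. So the trace field of $\Gamma'$ is $K$, and $\inv(\rho_s)=K$.

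It remains to prove the second assertion of (3). Let $\rho_i$ be the monodromy representation of $\bbV_i$. Choose a finite index subgroup $\Omega\subset\pi_1(S)$ such that each $\Gamma_i:=\rho_i(\Omega)$ is a torsion free subgroup of finite index in the integral points of $\bG_{\chi_i}$. By Theorem~\ref{thm:lattices}(2), every nontrivial normal subgroup of $\Gamma_i$ has finite index. Put $J_i:=\ker(\rho_i|_\Omega)$.

Let $i\neq j$. By Theorem~\ref{thm:local}, some vanishing cycle lies in exactly one of $\Delta_{\chi_i}$ and $\Delta_{\chi_j}$. An element of $\Omega$ which maps to a nonzero power of its meridian lies in exactly one of $J_i$ and $J_j$. So $J_i\neq J_j$. If $J_j$ were contained in $J_i$, then $\Gamma_i$ would be a proper quotient of $\Gamma_j$ and hence finite, which it is not. Thus $\rho_i(J_j)$ is a nontrivial normal subgroup of $\Gamma_i$.

The commutator of two nontrivial normal subgroups of $\Gamma_i$ is again nontrivial, because finite index subgroups of $\Gamma_i$ are not abelian. Taking the iterated commutator of the $J_j$ for $j\neq i$, we find that
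\[ \rho_i\Bigl(\,\bigcap_{j\neq i}J_j\Bigr) \]
is a nontrivial normal subgroup of $\Gamma_i$, and so has finite index. This holds for each $i$. Hence the image of $\Omega$ has finite index in $\Gamma_1\times\dots\times\Gamma_r$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
Choose one character of the covering group in each Galois orbit. These define local systems of finite order on $\cF$. Since $\cF'_s$ is connected, their characters $\chi_i$ have pairwise distinct kernels. Writing $K_i$ and $k_i$ for the associated fields, we have
\[ \rH^2(\cF'_s,\bbQ)\iso\bigoplus_iV_{\chi_i,K_i} \]
as rational representations of $\pi_1(S,s)$. By parts (2) and (3) of the main theorem, and Beauville's theorem for the trivial character, the monodromy group is commensurable with the group of integral points of $\prod_i\Res_{k_i/\bbQ}\bG_{\chi_i}$.
\end{proof}

\begin{remark}
Versality of $\cY\to S$ was used only to know that $\pi_1(\widetilde S)\to\Pi$ has image of finite index. By Zariski's Lefschetz theorem, this also holds for finite \'etale covers of the intersection of $\cU$ with a general line. So all the arithmetic groups in the main theorem occur, up to commensurability, as monodromy groups over curves.
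\end{remark}

\end{document}
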